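\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Gradient estimates and two-phase problems]{Gradient estimates for $\Delta_pu=F'(u)$ independent of $F'$ on a complete Riemannian manifold and two-phase free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Nash--Moser iteration to bound the gradient of solutions to $\Delta_pu=F'(u)$ in terms of the oscillations of $u$ and $F$ and a lower Ricci bound. No derivative of $F$ enters the estimate. This gives the uniform Lipschitz bound for the two-phase singular perturbation problem $\Delta_pu=\beta_\eps(u)$ for every $p>1$. To our knowledge that bound was open for $p\ne2$ even in Euclidean space, where the proof for $p=2$ rests on the Alt--Caffarelli--Friedman monotonicity formula. Our estimate also covers reaction-diffusion equations and Lagrangians whose growth depends on $u$. As a consequence, bounded local minimizers of $\int G(u,|\nabla u|)+F(u)$ are locally Lipschitz when $G$ is only measurable in $u$ and $F$ is bounded and lower semicontinuous. This includes the transmission functional $\int|\nabla u^+|^p+|\nabla u^-|^q$ for all $p,q>1$.
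\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The strength of a gradient estimate lies in how little its constant depends on. The estimate of Cheng and Yau \cite{CY} sees the manifold only through its dimension and a lower Ricci bound, and this is why it yields Liouville theorems and Harnack inequalities. Free boundary problems call for estimates that do not see the regularity of the nonlinearity, because the free boundary appears when the nonlinearity becomes singular.

Let $(M,g)$ be a complete Riemannian manifold of dimension $n\ge2$. We study the equation
\begin{equation}\label{eq}
\di\Big(G'(u,|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)-G_s(u,|\nabla u|)-F'(u)=\frac{G'(u,|\nabla u|)}{|\nabla u|}\,\partial_tu+b,
\end{equation}
where $b$ is a bounded measurable function and $G=G(s,\tau)$ is defined for $s\in\R$, $\tau\ge0$. Primes on $G$ denote derivatives in $\tau$. We assume that $G(s,\cdot)\in C^1[0,\infty)\cap C^2(0,\infty)$ and that, for some $1<p\le q<\infty$,
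\begin{equation}\label{G}
G(s,0)=G'(s,0)=0,\qquad 0<(p-1)G'\le\tau G''\le(q-1)G'\quad\text{for }\tau>0.
\end{equation}
For fixed $s$ this is the condition of Lieberman \cite{Li}. When $b=0$, the stationary solutions of \eqref{eq} are the critical points of
\begin{equation}\label{J}
J(u)=\int G(u,|\nabla u|)+F(u).
\end{equation}

If $G=\tau^p/p$ and $F'(s)=\beta_\eps(s)=\eps^{-1}\beta(s/\eps)$, the stationary equation is
\begin{equation}\label{flame}
\Delta_pu=\beta_\eps(u)+b.
\end{equation}
With $\beta\ge0$ supported in $[0,1]$, this is the model of flame propagation at high activation energy. The basic question is whether bounded solutions satisfy a Lipschitz bound independent of $\eps$. For $p=2$, Berestycki, Caffarelli and Nirenberg \cite{BCN} proved such a bound in the one-phase case $u\ge0$. Caffarelli \cite{Ca} treated the two-phase case, in which $u$ changes sign, using the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}. The parabolic equation
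\begin{equation}\label{flamet}
\Delta u-\partial_tu=\beta_\eps(u)+b
\end{equation}
was handled in \cite{CK,CLW} with a parabolic form of that formula. Teixeira and Zhang \cite{TZ} extended the formula to manifolds, with constants that involve the full curvature tensor.

For $p\neq2$ no such formula is available. Danielli, Petrosyan and Shahgholian \cite{DPS} proved the uniform bound for \eqref{flame} in the one-phase case. For two phases, Karakhanyan \cite{Ka} showed that limits of solutions are Lipschitz provided the gradients satisfy an a priori BMO estimate. For the limiting free boundary problem, Lipschitz continuity was proved by Dipierro and Karakhanyan \cite{DK} for minimizers of the $p$-energy, and by De Silva and Savin \cite{DS} for viscosity solutions of fully nonlinear equations. To our knowledge, the uniform Lipschitz bound for arbitrary sign-changing solutions of \eqref{flame} has remained open for every $p\ne2$.

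A related problem arises when the two phases have different growth. Colombo, Kim and Shahgholian \cite{CKS} studied minimizers of
\begin{equation}\label{pq}
\int|\nabla u^+|^p+|\nabla u^-|^q
\end{equation}
and proved that they are H\"older continuous. As far as we know, their Lipschitz continuity has also remained open. The functional \eqref{pq} is of the form \eqref{J} with $G$ discontinuous in $s$. In one dimension, minimizers of autonomous functionals are Lipschitz under very weak assumptions on the dependence on $s$, because the Hamiltonian is conserved \cite{AAB}. In higher dimensions, the general theory for measurable integrands of standard growth gives H\"older continuity \cite{GG}.

Our aim is to settle both problems with one estimate. The method comes from Han, He and Wang \cite{HHW}, who built on Wang and Zhang \cite{WZ}. They replace the maximum principle by three steps: an integral inequality in which the cut-off function is differentiated only once, an $L^{\alpha}$-bound with large $\alpha$ produced by a superlinear term, and Nash--Moser iteration based on Saloff-Coste's Sobolev inequality. Their starting point is the Bochner formula for $|\nabla u|^2$, so their constants involve derivatives of the reaction term. We apply the three steps to the Hamiltonian
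\[
P=H(u,|\nabla u|)-F(u),\qquad H(s,\tau)=\tau G'(s,\tau)-G(s,\tau).
\]

This is the classical $P$-function of Payne and Philippin \cite{PP}, Modica \cite{Mo}, and Caffarelli, Garofalo and Seg\`ala \cite{CGS}. Banerjee and Garofalo \cite{BG} used it for the evolution \eqref{eq} with $G=\tau^p/p$. In these works $P$ satisfies a differential inequality with a drift proportional to $F'(u)$. For \eqref{flame} the drift has size $1/\eps$, which obstructs a pointwise argument with a cut-off function. We observe that the inequality has a divergence form containing neither $F'$ nor $G_s$, and that this form is uniformly elliptic where $P$ is large. That is all the integral method needs.

We now state our results. Write $B_R=B_R(o)$, $Q_R=B_R\times(-R^2,0)$ and $G^*(s,\sigma)=\sup_{\tau\ge0}(\sigma\tau-G(s,\tau))$. Solutions are understood as in Definition \ref{def}.

\begin{thm}\label{t1}
Let $(M,g)$ be complete with $\ric\ge-(n-1)\kappa g$, $\kappa\ge0$. Let $G\in C^2(\R\times(0,\infty))$ satisfy \eqref{G}, and let $F\in C^1(\R)$ satisfy $0\le F\le\Lambda$. Then, for every bounded solution $u$ of \eqref{eq} in $Q_R$ and every $\delta\in(0,1]$,
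\begin{multline*}
\sup_{Q_{R/2}}\big(H(u,|\nabla u|)-F(u)\big)\\
\le\delta\Lambda+C\sup_{s}G\Big(s,\frac{1+\sqrt\kappa R}{R}\osc_{Q_R}u\Big)+2\sup_sG^*\big(s,R\|b\|_\infty\big),
\end{multline*}
where $C$ depends only on $n$, $p$, $q$ and $\delta$.
\end{thm}

The first consequence is the uniform bound for the two-phase problem.

\begin{cor}\label{c1}
Let $M$ be as in Theorem \ref{t1}, and let $p>1$, $\eps>0$ and $\beta\in C(\R)\cap L^1(\R)$. Every bounded weak solution of \eqref{flame} in $B_R$ satisfies
\[
\sup_{B_{R/2}}|\nabla u|\le C_{n,p}\Big(\|\beta\|_{L^1}^{1/p}+\frac{1+\sqrt\kappa R}{R}\osc_{B_R}u+\big(R\|b\|_\infty\big)^{\frac1{p-1}}\Big).
\]
Bounded weak solutions of \eqref{flamet} in $Q_R$ satisfy the same estimate with $p=2$ and with cylinders in place of balls.
\end{cor}

\begin{rem}\rm
Corollary \ref{c1} extends the earlier results as follows.
\begin{itemize}
\item It removes the condition $u\ge0$ of \cite{DPS} and the BMO hypothesis of \cite{Ka}. The solutions need not be minimizers.
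\item For $p=2$ it gives the gradient bounds of \cite{Ca,CLW} without a monotonicity formula and without any condition on the sign or support of $\beta$.
\item The geometry enters only through $n$ and $\kappa$.
\end{itemize}
Theorem \ref{t1} also applies when $\beta$ is not integrable but has a bounded primitive, for example $\beta=\sin$.
\end{rem}

Since $\delta$ is arbitrary, Theorem \ref{t1} is also a local form of Modica's inequality. For the Laplacian on manifolds, see Ratto and Rigoli \cite{RR}.

\begin{cor}\label{c2}
Let $M$ be complete with $\ric\ge0$, and let $u\in C^1(M)$ be a weak solution of $\Delta_pu=F'(u)$, where $p>1$ and $0\le F\in C^1(\R)$. Suppose either that $u$ is bounded, or that $F$ is bounded and $\osc_{B_R}u=o(R)$ as $R\to\infty$. Then $\frac{p-1}{p}|\nabla u|^p\le F(u)$ on $M$.
\end{cor}

Next we drop the smoothness of $G$ and $F$ in $s$. A function $u\in W^{1,1}_{loc}(\Omega)$ is a \emph{local minimizer} of \eqref{J} if, for every open $U\Subset\Omega$, its energy on $U$ is finite and is at most that of any $v\in W^{1,1}_{loc}(\Omega)$ with $\operatorname{supp}(v-u)\subset U$.

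\begin{thm}\label{t2}
Let $M$ be as in Theorem \ref{t1} and let $\Omega\subset M$ be open. Let $G$ be a Borel function satisfying \eqref{G} and
\[
0<\inf_sG(s,1)\le\sup_sG(s,1)<\infty.
\]
Let $F$ be lower semicontinuous with $0\le F\le\Lambda$. Then every locally bounded local minimizer $u$ of \eqref{J} in $\Omega$ is locally Lipschitz. If $\overline{B_R}\subset\Omega$, then
\begin{equation}\label{t2est}
G(u,|\nabla u|)\le C_{n,p,q}\Big(\Lambda+\sup_sG\Big(s,\frac{1+\sqrt\kappa R}{R}\osc_{B_R}u\Big)\Big)\quad\text{a.e. in }B_{R/2}.
\end{equation}
\end{thm}

\begin{cor}\label{c3}
Let $p,q\in(1,\infty)$ and $\lambda_\pm\ge0$. Every locally bounded local minimizer of
\[
\int|\nabla u^+|^p+|\nabla u^-|^q+\lambda_+\mathbf 1_{\{u>0\}}+\lambda_-\mathbf 1_{\{u<0\}}
\]
is locally Lipschitz. In particular, so are the minimizers of \eqref{pq} studied in \cite{CKS}.
\end{cor}

\begin{rem}\rm
There is no restriction on the ratio $q/p$, and $G$ and $F$ may have infinitely many jumps. Lipschitz continuity is optimal, since one-dimensional two-phase minimizers have corners. We do not treat anisotropic integrands. Nor do we treat $\Delta_pu-\partial_tu=\beta_\eps(u)$ for $p\ne2$, since the factor in front of $\partial_tu$ in \eqref{eq} is used in the proof.
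\end{rem}

Section \ref{s2} fixes the notation, recalls the Sobolev inequality and derives the pointwise identities. Section \ref{s3} proves Theorem \ref{t1} and Corollaries \ref{c1} and \ref{c2}. Minimizers are treated in Section \ref{s4}.

\section{Preliminaries}\label{s2}

Integrating \eqref{G} gives $pG\le\tau G'\le qG$. Since $H'=\tau G''$, it follows that
\begin{equation}\label{el1}
\begin{gathered}
(p-1)G\le H\le(q-1)G,\qquad H\le\tau G'\le\tfrac{p}{p-1}H,\\
(p-1)H\le\tau H'=\tau^2G''\le\tfrac{p(q-1)}{p-1}H.
\end{gathered}
\end{equation}
Hence, for $\lambda\ge1$,
\begin{equation}\label{el2}
\lambda^pG(s,\tau)\le G(s,\lambda\tau)\le\lambda^qG(s,\tau),\qquad H(s,\lambda\tau)\ge\lambda^{p-1}H(s,\tau).
\end{equation}
Moreover $H(s,\tau)=G^*(s,G'(s,\tau))$, and $G^*(s,\cdot)$ is strictly increasing on $[0,\infty)$.

\begin{defn}\label{def}
We call $u$ a solution of \eqref{eq} in an open subset of $M\times\R$ if $u$ and $\nabla u$ are continuous, $\nabla^2u$ and $\partial_tu$ belong to $L^2_{loc}(\{\nabla u\ne0\})$, and \eqref{eq} holds almost everywhere on $\{\nabla u\neq0\}$. A function on a ball is regarded as a function independent of $t$.
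\end{defn}

\begin{rem}\label{reg}\rm
Suppose that $G$ satisfies \eqref{G} and $G'=\tau^{p-1}\theta(s,\tau)$, where $\theta$ is smooth for $\tau>0$, lies between two positive constants, and has bounded derivative $\theta_s$. Then bounded weak solutions of the stationary equation are of class $C^{1,\gamma}_{loc}$ by Tolksdorf's theorem \cite{To}. Near a point where $\nabla u\ne0$ the equation is uniformly elliptic, so $u\in W^{2,2}$ there by difference quotients. Thus $u$ is a solution in the sense of Definition \ref{def}. The same holds for bounded weak solutions of \eqref{flamet}, by the $L^r$ theory of the heat equation. We use these facts only qualitatively.
\end{rem}

We need the following case of the Sobolev inequality in \cite{SC}.

\begin{lem}[Saloff-Coste]\label{sob}
Let $M$ be complete with $\ric\ge-(n-1)g$, and put $\nu=\max\{n,3\}$. For every ball $B$ of radius $1$ and every $v\in W^{1,2}_0(B)$,
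\[
\Big(\frac1{|B|}\int_B|v|^{\frac{2\nu}{\nu-2}}\Big)^{\frac{\nu-2}{\nu}}\le\frac{C_n}{|B|}\int_B\big(|\nabla v|^2+v^2\big).
\]
\end{lem}

Put $w=|\nabla u|$. On $\{w>0\}$ define
\[
N=\frac{\nabla u}{w},\qquad h=\di N,\qquad V=\frac{\partial_tu}{w},\qquad \xi=V-h,\qquad X=\nabla_NN+\xi N.
\]
Let $S$ be the second fundamental form of the level sets of $u$, so that $h^2\le(n-1)|S|^2$. We write $\partial_N$ for the derivative along $N$ and $\nabla^\top$ for the part of the gradient orthogonal to $N$. Since $\nabla w=\nabla^2u(N,\cdot)$, we have $\nabla_NN=\nabla^\top w/w$. In particular $|\xi|\le|X|$.

The first lemma does not use the equation.

\begin{lem}\label{geo}
If $u$ is smooth, then on $\{w>0\}$
\begin{gather}
\di X-\partial_NV=|S|^2+\xi h+\ric(N,N),\label{boch}\\
(\partial_t-V\partial_N)u=0,\qquad(\partial_t-V\partial_N)w=w\,\partial_NV.\label{kin}
\end{gather}
\end{lem}

\begin{proof}
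Commuting covariant derivatives gives Bochner's identity for the vector field $N$:
\[
\di(\nabla_NN-hN)=\operatorname{tr}(\nabla N\circ\nabla N)-h^2+\ric(N,N).
\]
The endomorphism $\nabla N$ takes values in $N^\perp$, and on $N^\perp$ it is the symmetric operator $S$. So the trace equals $|S|^2$. Now $\nabla_NN-hN=X-VN$ and $\di(VN)=\partial_NV+Vh$, which gives \eqref{boch}.

The first identity in \eqref{kin} is the definition of $V$. The second follows from $\partial_tw=\la N,\nabla\partial_tu\ra=\partial_N(wV)$.
\end{proof}

The second lemma is the only place where the equation is used. Here $G$ and its derivatives are evaluated at $(u,w)$.

\begin{lem}\label{flux}
If $u$ is a solution of \eqref{eq} and $P=H(u,w)-F(u)$, then almost everywhere on $\{w>0\}$
\begin{equation}\label{X}
X=\frac{\nabla^\top P}{w^2G''}+\Big(\frac{\partial_NP}{wG'}-\frac{b}{G'}\Big)N.
\end{equation}
\end{lem}

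\begin{proof}
Since $\nabla^\top u=0$, we have $\nabla^\top P=wG''\nabla^\top w=w^2G''\nabla_NN$. Expanding the divergence in \eqref{eq} gives
\[
G''\partial_Nw+wG_s'-G_s-F'(u)=G'(V-h)+b.
\]
The left-hand side equals $\partial_NP/w$, because $\partial_Nu=w$. Thus $\xi=\partial_NP/(wG')-b/G'$.
\end{proof}

Together, \eqref{boch} and \eqref{X} form an equation for $P$ in divergence form, in which no derivative with respect to $s$ appears.

\section{Gradient estimates for solutions to \texorpdfstring{\eqref{eq}}{(1.1)}}\label{s3}

The proof of Theorem \ref{t1} has three parts. We first derive an integral inequality, then deduce an $L^\alpha$-bound, and finally iterate.

We work in a normalized setting, to which the general case is reduced in Section \ref{s33}. Let $u$ be a solution in a neighborhood of $\overline{Q_1}$, and assume
\begin{equation}\label{norm}
\begin{gathered}
\ric\ge-(n-1)g,\qquad0\le F\le2/\delta,\qquad(q-1)\sup_sG(s,1)\le1,\\
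\|b\|_\infty\le G'(s,\tau)\quad\text{whenever }H(s,\tau)\ge1.
\end{gathered}
\end{equation}
The letters $a,a_1,a_2,\dots$ denote positive constants depending only on $n,p,q,\delta$, and $a$ may change from line to line. We divide the Riemannian measure by $|B_1|$, and write $\int$ for integrals over $B_1$ and $\iint$ for integrals over $Q_1$. Thus $\iint1=1$. Set
\[
f=\max\{P,1\},\qquad Y=|\nabla\log f|.
\]

On $\{P>1\}$ we have $P\le H(u,w)\le(1+2/\delta)P$. By \eqref{el1}, both $wG'$ and $w^2G''$ lie between $P/a$ and $aP$ on this set, and $|b|\le G'$ there by \eqref{norm}. Lemma \ref{flux} therefore gives
\begin{equation}\label{ell}
|X|\le a(Y+1),\qquad\la\nabla\log f,X\ra\ge2a_1Y^2-Y\ge a_1Y^2-a\qquad\text{on }\{P>1\}.
\end{equation}
Also $H(s,\tau)\le(q-1)G(s,\tau)\le\max\{1,\tau^q\}$ by \eqref{el1}, \eqref{el2} and \eqref{norm}. Hence
\begin{equation}\label{super}
w\ge f^{1/q}>1\qquad\text{on }\{P>1\}.
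\end{equation}

\subsection{An integral inequality}\label{s31}

For $\alpha\ge\max\{2,2/(p-1)\}$ put $\Psi(y)=\max\{y,1\}^\alpha-1$ and
\[
\mathcal E(s,\tau)=\tau\int_0^\tau\Psi\big(H(s,\sigma)-F(s)\big)\frac{d\sigma}{\sigma^2}.
\]
The integrand vanishes for $\sigma\le1$. The function $\mathcal E$ is $C^1$, because $\Psi'$ has a single jump and $H(s,\cdot)$ is strictly increasing. Define
\[
\psi=\Psi(P)=f^\alpha-1,\qquad E=\mathcal E(u,w).
\]
Both vanish where $w\le1$. A product of $\psi$, $\nabla\psi$ or $E$ with a quantity defined only on $\{w>0\}$ is taken to be zero there.

\begin{lem}\label{E}
We have $0\le E\le\psi$ and $f^\alpha\le2+a\alpha E$.
\end{lem}

\begin{proof}
Both claims are clear where $P\le1$, so let $P>1$. For $0<\sigma\le w$ put $y(\sigma)=H(u,\sigma)-F(u)$ and $\lambda=(\sigma/w)^{p-1}$. By \eqref{el2} and $F\ge0$ we have $y(\sigma)\le\lambda P$, and so $\Psi(y(\sigma))\le\lambda^\alpha\psi$. Integrating,
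\[
E\le\frac{\psi}{(p-1)\alpha-1}\le\psi.
\]
Where $y\ge1$ we have $\sigma y'(\sigma)=\sigma^2G''(u,\sigma)\le ay$. Therefore
\[
E\ge\int_0^w\Psi(y(\sigma))\frac{d\sigma}{\sigma}\ge\frac1a\int_1^f(y^\alpha-1)\frac{dy}{y}=\frac{f^\alpha-1-\log f^\alpha}{a\alpha}\ge\frac{f^\alpha-2}{2a\alpha}.\qedhere
\]
\end{proof}

By a cut-off function we mean a Lipschitz function $\eta\ge0$ with compact support in $B_1\times(-1,0]$. We write
\[
\mathcal R(\alpha,\eta)=\iint f^\alpha\big(\alpha\eta^2+|\nabla\eta|^2+\eta|\partial_t\eta|\big).
\]

\begin{lem}\label{energy}
There is $\alpha_*=\alpha_*(n,p,q,\delta)\ge2$ such that, for all $\alpha\ge\alpha_*$ and all cut-off functions $\eta$,
\begin{equation}\label{en}
\sup_{-1<t\le0}\int E\eta^2+\iint\big(\alpha f^\alpha Y^2+\psi h^2\big)\eta^2\le a_3\,\mathcal R(\alpha,\eta).
\end{equation}
\end{lem}

\begin{proof}
We first establish an identity that does not use the equation. Suppose for the moment that $u$ is smooth. Since $\tau\partial_\tau\mathcal E=\mathcal E+\Psi(H-F)$, the identities \eqref{kin} give $(\partial_t-V\partial_N)E=(E+\psi)\partial_NV$. Equivalently,
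\begin{equation}\label{transport}
\psi\,\partial_NV=\partial_tE-\di(EVN)+EVh.
\end{equation}
Multiply \eqref{boch} by $\psi\eta^2$, substitute \eqref{transport}, and integrate by parts over $B_1\times(-1,t_1)$, where $t_1\le0$. Using $V=h+\xi$, we obtain
\begin{equation}\label{id}
\int_{t=t_1}E\eta^2+\int_{-1}^{t_1}\!\!\int\Big(\la\nabla\psi,X\ra+\psi|S|^2+Eh^2\Big)\eta^2=\int_{-1}^{t_1}\!\!\int\mathcal Z,
\end{equation}
where
\begin{align*}
\mathcal Z={}&2E\eta\,\partial_t\eta-\psi\ric(N,N)\eta^2-(\psi+E)\xi h\,\eta^2\\
&-2\psi\eta\la X,\nabla\eta\ra-2E(h+\xi)\eta\,\partial_N\eta.
\end{align*}

The identity \eqref{id} involves no third derivatives, and it extends to functions with the regularity in Definition \ref{def}. Indeed, mollification gives smooth $u_j$ such that $u_j\to u$ and $\nabla u_j\to\nabla u$ uniformly on $\overline{Q_1}$, while $\nabla^2u_j\to\nabla^2u$ and $\partial_tu_j\to\partial_tu$ in $L^2(\overline{Q_1}\cap\{w\ge1/2\})$. For large $j$ all integrands vanish on $\{w<1/2\}$. On the remaining set $\psi$, $E$ and $N$ converge uniformly, and $S$, $h$, $\xi$, $X$ converge in $L^2$. So does $\nabla\psi$, because truncation is continuous in $W^{1,2}$. Hence \eqref{id} passes to the limit.

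We now use the equation through \eqref{ell}. Since $\nabla\psi=\alpha f^\alpha\nabla\log f$,
\[
\la\nabla\psi,X\ra\ge\alpha f^\alpha(a_1Y^2-a).
\]
By $0\le E\le\psi\le f^\alpha$, the bound $|\xi|\le|X|\le a(Y+1)$, the Ricci bound and Young's inequality,
\[
\mathcal Z\le\frac{\psi h^2\eta^2}{2(n-1)}+a_2f^\alpha\big(Y^2\eta^2+\eta^2+|\nabla\eta|^2+\eta|\partial_t\eta|\big).
\]
Take $\alpha_*=\max\{2,2/(p-1),2a_2/a_1\}$. Discarding $Eh^2$ and using $|S|^2\ge h^2/(n-1)$, we get from \eqref{id}
\[
\int_{t=t_1}E\eta^2+\int_{-1}^{t_1}\!\!\int\Big(\frac{a_1\alpha}{2}f^\alpha Y^2+\frac{\psi h^2}{2(n-1)}\Big)\eta^2\le a\,\mathcal R(\alpha,\eta).
\]
As $t_1$ is arbitrary, \eqref{en} follows.
\end{proof}

\subsection{\texorpdfstring{$L^{\alpha}$-bound of $f$ in the cylinder of radius $3/4$}{Integral bound of f in the cylinder of radius 3/4}}\label{s32}

In \cite{HHW} a superlinear term is supplied by the equation. Here it comes from the identity $\partial_Nu=w$ together with \eqref{super}.

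\begin{lem}\label{Lalpha}
There is a constant $a_5\ge1$ with the following property. If $\alpha\ge\alpha_*$ and $|u|\le\eps_0\le(2a_5\alpha^2)^{-1}$ on $Q_1$, then
\[
\iint_{Q_{3/4}}f^\alpha\le10.
\]
\end{lem}

\begin{proof}
For almost every $t$ we have $\int\di(u\psi\eta^2N)=0$. Therefore
\[
\int\psi w\eta^2\le\eps_0\int\Big(\psi|h|\eta^2+\alpha f^\alpha Y\eta^2+2\psi\eta|\nabla\eta|\Big).
\]
Use $|h|\le h^2+1$ and $Y\le Y^2+1$, and integrate in time. Then \eqref{en} and \eqref{super} give
\[
\iint\psi f^{1/q}\eta^2\le a_4\eps_0\,\mathcal R(\alpha,\eta).
\]
Distinguishing the cases $f^\alpha\ge2$ and $f^\alpha<2$, we see that $f^{\alpha+1/q}\le2\psi f^{1/q}+4$. Hence, if $\eta\le1$,
\begin{equation}\label{absorb}
\iint f^{\alpha+1/q}\eta^2\le4+2a_4\eps_0\,\mathcal R(\alpha,\eta).
\end{equation}

Choose a cut-off function $\gamma$ with $0\le\gamma\le1$, $\gamma=1$ on $Q_{3/4}$ and $|\nabla\gamma|,|\partial_t\gamma|\le8$. Put $\eta=\gamma^{q\alpha+1}$ and $\phi=f\gamma^{2q}$. Then
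\[
f^{\alpha+1/q}\eta^2=\phi^{\alpha+1/q},\qquad\alpha\eta^2+|\nabla\eta|^2+\eta|\partial_t\eta|\le a\alpha^2\gamma^{2q\alpha}.
\]
Since $\phi^\alpha\le1+\phi^{\alpha+1/q}$, inequality \eqref{absorb} yields
\[
\iint\phi^\alpha\le5+a_5\eps_0\alpha^2\iint\phi^\alpha\le5+\frac12\iint\phi^\alpha.
\]
The integral is finite because $f$ is bounded on $\overline{Q_1}$, and the lemma follows.
\end{proof}

\subsection{Nash--Moser iteration (Proof of Theorem \ref{t1})}\label{s33}

\begin{lem}\label{moser}
There is $\eps_0=\eps_0(n,p,q,\delta)\in(0,1)$ such that, if \eqref{norm} holds and $|u|\le\eps_0$ on $Q_1$, then $P\le2$ on $Q_{1/2}$.
\end{lem}

\begin{proof}
Let $\alpha\ge\alpha_*$ and $v=f^{\alpha/2}\eta$. We have
\[
|\nabla v|^2\le\tfrac12\alpha^2f^\alpha Y^2\eta^2+2f^\alpha|\nabla\eta|^2,\qquad v^2\le2\eta^2+a\alpha E\eta^2,
\]
the second by Lemma \ref{E}. At each time, $\int\eta^2\le2\iint\eta|\partial_t\eta|\le2\mathcal R(\alpha,\eta)$. So \eqref{en} gives
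\[
\sup_t\int v^2+\iint\big(|\nabla v|^2+v^2\big)\le a\alpha\,\mathcal R(\alpha,\eta).
\]
Put $\chi=1+2/\nu$. By H\"older's inequality and Lemma \ref{sob},
\begin{equation}\label{step}
\iint v^{2\chi}\le C_n\Big(\sup_t\int v^2\Big)^{2/\nu}\iint\big(|\nabla v|^2+v^2\big)\le\big(a\alpha\,\mathcal R(\alpha,\eta)\big)^\chi.
\end{equation}

Let $\alpha_0\ge\alpha_*$, and for $l=0,1,\dots$ set $\alpha_l=\alpha_0\chi^l$ and $r_l=\frac12+4^{-l-1}$. Choose cut-off functions $\eta_l\le1$ that equal $1$ on $Q_{r_{l+1}}$, are supported in $\overline{Q_{r_l}}$, and satisfy $|\nabla\eta_l|+|\partial_t\eta_l|\le C4^l$. Then \eqref{step} gives
\[
\|f\|_{L^{\alpha_{l+1}}(Q_{r_{l+1}})}\le\big(a_616^l\alpha_l^2\big)^{1/\alpha_l}\|f\|_{L^{\alpha_l}(Q_{r_l})}.
\]
The series $\sum\chi^{-l}$ and $\sum l\chi^{-l}$ converge, so iteration yields
\[
\sup_{Q_{1/2}}f\le\exp\Big(a_7\frac{1+\log\alpha_0}{\alpha_0}\Big)\|f\|_{L^{\alpha_0}(Q_{3/4})}.
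\]
Fix $\alpha_0$ so large that the exponential factor times $10^{1/\alpha_0}$ is at most $2$. Then set $\eps_0=(2a_5\alpha_0^2)^{-1}$ and apply Lemma \ref{Lalpha} with $\alpha=\alpha_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We may assume that $\omega=\osc_{Q_R}u$ is positive and that the right-hand side of the estimate is finite. Fix $(x_0,t_0)\in Q_{R/2}$ and put $u_0=u(x_0,t_0)$,
\begin{gather*}
r=\frac{R}{2(1+\sqrt\kappa R)},\qquad\lambda=\frac{\omega}{\eps_0r},\\
K=\frac{\delta\Lambda}{2}+(q-1)\sup_sG(s,\lambda)+\sup_sG^*(s,r\|b\|_\infty).
\end{gather*}
The closure of $B_r(x_0)\times(t_0-r^2,t_0)$ lies in $Q_R$, and $\kappa r^2\le1$. Rescale by $\tilde g=r^{-2}g$, $\tilde t=(t-t_0)/r^2$ and
\begin{gather*}
\tilde u=\frac{u-u_0}{\lambda r},\qquad\tilde b=\frac{\lambda r}{K}\,b,\\
\tilde G(s,\tau)=\frac{G(u_0+\lambda rs,\lambda\tau)}{K},\qquad\tilde F(s)=\frac{F(u_0+\lambda rs)}{K}.
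\end{gather*}
Then $\tilde u$ solves \eqref{eq} with the rescaled data, $\tilde G$ satisfies \eqref{G}, $|\tilde u|\le\eps_0$, and $\tilde P=P/K$.

The first three conditions in \eqref{norm} are immediate. For the last one, suppose $\tilde H\ge1$. In the original variables this says $G^*(s,G')=H\ge K\ge G^*(s,r\|b\|_\infty)$. Hence $G'\ge r\|b\|_\infty$, that is, $\tilde G'\ge\|\tilde b\|_\infty$.

Lemma \ref{moser} and the continuity of $P$ now give $P(x_0,t_0)\le2K$. Finally $r\le R$, and by \eqref{el2}
\[
G(s,\lambda)\le(2/\eps_0)^q\,G\Big(s,\frac{1+\sqrt\kappa R}{R}\,\omega\Big).
\]
This proves the theorem.
\end{proof}

\subsection{Proof of Corollaries \ref{c1} and \ref{c2}}

\begin{proof}
Take $G=\tau^p/p$. Then $H=\frac{p-1}{p}\tau^p$ and $G^*(s,\sigma)=\frac{p-1}{p}\sigma^{p/(p-1)}$. By Remark \ref{reg}, Theorem \ref{t1} applies to the solutions in both corollaries.

For Corollary \ref{c1}, let $F$ be the primitive of $\beta_\eps$ with $\inf F=0$. Then $F\le\|\beta\|_{L^1}$ for every $\eps$, and the estimate is Theorem \ref{t1} with $\delta=1$.

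For Corollary \ref{c2} we may assume that $F$ is bounded: if $u$ is bounded, multiply $F$ by a nonnegative cut-off function equal to $1$ near the range of $u$. Apply Theorem \ref{t1} with $\kappa=0$ and $b=0$. Let $R\to\infty$, and then let $\delta\to0$.
\end{proof}

\section{Lipschitz continuity of minimizers}\label{s4}

Minimizers of \eqref{J} need not be unique. We therefore add a penalty that selects the given one, and treat the penalty as the term $b$ in \eqref{eq}. Throughout this section the hypotheses of Theorem \ref{t2} hold, and $B=B_R$ with $\overline B\subset\Omega$. Let $I$ be the smallest closed interval containing the essential range of $u$ on $B$. Since $G(s,\tau)\ge c\tau^p$ for $\tau\ge1$, we have $u\in W^{1,p}(B)$.

\subsection{Approximation of the integrand}

Write $G'=\tau^{p-1}\theta(s,\tau)$. The inequalities in \eqref{G} say that $\theta>0$ and
\begin{equation}\label{theta}
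0\le\tau\,\partial_\tau\theta\le(q-p)\theta.
\end{equation}
Also $\theta(s,1)$ lies between two positive constants. For $j\ge1$ let $\theta^j(s,\tau)=\theta(s,\bar\tau)$, where $\bar\tau$ is the point of $[1/j,j]$ nearest to $\tau$. Put $G^j(s,\tau)=\int_0^\tau\sigma^{p-1}\theta^j(s,\sigma)\,d\sigma$. Since $\theta$ is nondecreasing in $\tau$,
\begin{equation}\label{trunc}
G^j\le G+Cj^{-p}\quad\text{everywhere},\qquad G^j\ge G\quad\text{for }\tau\le j.
\end{equation}

Let $\varrho_j$ be a standard mollifier on $\R$ of radius $\eps_j\le1/j$. Convolve $\theta^j$ with $\varrho_j$ in each of the variables $s$ and $\log\tau$, and call the result $\theta_j$. Put $G_j(s,\tau)=\int_0^\tau\sigma^{p-1}\theta_j(s,\sigma)\,d\sigma$. The inequalities \eqref{theta} are linear and survive both operations. So $G_j$ satisfies \eqref{G} and the assumptions of Remark \ref{reg}. Moreover, with $*$ denoting convolution in $s$ alone,
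\begin{equation}\label{moll}
e^{-q\eps_j}\,\varrho_j*G^j\le G_j\le e^{q\eps_j}\,\varrho_j*G^j.
\end{equation}
In particular $G_j(s,1)$ lies between two positive constants independent of $j$ and $s$.

Fix $j$ and let the radius of the mollifier tend to zero. Then $\varrho_j*G^j\to G^j$ for all $\tau$ and all $s$ outside a null set $Z$. To see this, take the common Lebesgue points for rational $\tau$, and use that $G^j$ is locally Lipschitz in $\tau$ uniformly in $s$. Since $\nabla u=0$ almost everywhere on $u^{-1}(Z)$ and $G^j\le C_j\tau^p$, dominated convergence applies. In view of \eqref{trunc}, we can therefore choose the radii $\eps_j$ so that
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\int_BG_j(u,|\nabla u|)\le\int_BG(u,|\nabla u|).
\end{equation}

Next let $\bar F=F$ on $I$ and $\bar F=\Lambda$ outside $I$. This function is lower semicontinuous and $\bar F\ge F$. Let $F_j$ be the mollification, at radius $j^{-2}$, of the function $s\mapsto\inf_{s'}(\bar F(s')+j|s-s'|)$. Then $0\le F_j\le\Lambda$, and
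\begin{equation}\label{Fj}
F_j\le F+1/j\ \text{ on }I,\qquad\liminf_{j\to\infty}F_j(s_j)\ge F(s)\ \text{ whenever }s_j\to s.
\end{equation}
Also $F_j=\Lambda$ outside the interior of a closed interval $I_j\supset I$, with $|I_j|\to|I|$.

The proof of the next lemma uses affine minorants, as in De Giorgi, Buttazzo and Dal Maso \cite{DBD}.

\begin{lem}\label{lsc}
Let $v_j\to v$ locally uniformly in $B$, with $|\nabla v_j|$ locally bounded uniformly in $j$. If $G_j(v_j,|\nabla v_j|)\to\Gamma$ weakly-$*$ in $L^\infty_{loc}(B)$, then $\Gamma\ge G(v,|\nabla v|)$ almost everywhere.
\end{lem}

\begin{proof}
For $c>0$ put $m_c(s)=\inf_{\tau>0}(G(s,\tau)+c)/\tau$. This is a bounded nonnegative Borel function of $s$, and it is concave, hence continuous, in $c$. We have $G(s,\tau)\ge m_c(s)\tau-c$, with equality when $c=H(s,\tau)$. Therefore
\begin{equation}\label{sup}
G(s,\tau)=\sup\{m_c(s)\tau-c:\ c>0\text{ rational}\}.
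\end{equation}

Fix $c$. Let $\Pi$ and $\Pi_j$ be the primitives of $m_c$ and $\varrho_j*m_c$ that vanish at $0$. On any compact subset of $B$ and for large $j$, \eqref{trunc} and \eqref{moll} give
\[
G_j(v_j,|\nabla v_j|)\ge e^{-q\eps_j}\big(|\nabla\Pi_j(v_j)|-c\big).
\]
Now $\Pi_j(v_j)\to\Pi(v)$ locally uniformly, and $|\nabla\Pi(v)|=m_c(v)|\nabla v|$ almost everywhere. Test the last inequality with nonnegative continuous functions of compact support. Lower semicontinuity of the total variation gives $\Gamma\ge m_c(v)|\nabla v|-c$ almost everywhere. The lemma follows from \eqref{sup}.
\end{proof}

\subsection{Proof of Theorem \ref{t2} and Corollary \ref{c3}}

\begin{proof}
Fix $\mu>0$. By the direct method, the functional
\[
J_j(v)=\int_BG_j(v,|\nabla v|)+F_j(v)+\frac\mu2(v-u)^2
\]
has a minimizer $v_j$ in $u+W^{1,p}_0(B)$. Projecting the values of $v_j$ onto $I_j$ increases none of the three terms, so we may assume that $v_j$ takes values in $I_j$. By Remark \ref{reg}, $v_j$ is a stationary solution of \eqref{eq} with data $G_j$, $F_j$ and
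\[
b_j=\mu(v_j-u),\qquad\|b_j\|_\infty\le\mu|I_j|.
\]

By \eqref{el2}, $G_j(s,\tau)\ge c\min\{\tau^p,\tau^q\}$ with $c>0$ independent of $j$ and $s$. Hence
\[
G_j^*(s,\sigma)\le C\big(\sigma^{p/(p-1)}+\sigma^{q/(q-1)}\big).
\]
Apply Theorem \ref{t1} with $\delta=1$ on balls contained in $B$, and use \eqref{el1}. It shows that $G_j(v_j,|\nabla v_j|)$ and $|\nabla v_j|$ are locally bounded in $B$, uniformly in $j$. Applied on $B$ itself, together with \eqref{trunc} and \eqref{moll}, it gives
\begin{multline}\label{unif}
\limsup_{j\to\infty}\,\sup_{B_{R/2}}G_j(v_j,|\nabla v_j|)\\
\le C_{n,p,q}\Big(\Lambda+\sup_sG\Big(s,\frac{1+\sqrt\kappa R}{R}|I|\Big)\Big)+\epsilon(\mu),
\end{multline}
where $\epsilon(\mu)\to0$ as $\mu\to0$.

By minimality, \eqref{limsup} and \eqref{Fj},
\[
\limsup_jJ_j(v_j)\le\limsup_jJ_j(u)\le\int_BG(u,|\nabla u|)+F(u).
\]
Thus $v_j$ is bounded in $W^{1,p}(B)$. Along a subsequence, $v_j$ converges weakly in $W^{1,p}(B)$ and locally uniformly to some $v\in u+W^{1,p}_0(B)$, and $G_j(v_j,|\nabla v_j|)$ converges weakly-$*$ in $L^\infty_{loc}(B)$ to some $\Gamma$. All integrands are nonnegative. Lemma \ref{lsc}, \eqref{Fj} and Fatou's lemma therefore give
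\[
\int_BG(v,|\nabla v|)+F(v)+\frac\mu2(v-u)^2\le\liminf_jJ_j(v_j)\le\int_BG(u,|\nabla u|)+F(u).
\]
The function $v$, extended by $u$ outside $B$, is an admissible competitor for $u$. Hence $\int_B(v-u)^2=0$, and $u=v$ is locally Lipschitz in $B$. Moreover $G(u,|\nabla u|)\le\Gamma$, and on $B_{R/2}$ the function $\Gamma$ is bounded by the right-hand side of \eqref{unif}. Letting $\mu\to0$ proves \eqref{t2est}.

For Corollary \ref{c3}, take $G(s,\tau)=\tau^p$ for $s>0$ and $G(s,\tau)=\tau^q$ for $s\le0$. Then \eqref{G} holds with the exponents $\min\{p,q\}$ and $\max\{p,q\}$. The potential $F=\lambda_+\mathbf 1_{(0,\infty)}+\lambda_-\mathbf 1_{(-\infty,0)}$ is bounded and lower semicontinuous, so Theorem \ref{t2} applies. The minimizers of \eqref{pq} in \cite{CKS} are locally H\"older continuous, and in particular locally bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984).

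\bibitem{AAB} L. Ambrosio, O. Ascenzi and G. Buttazzo, \emph{Lipschitz regularity for minimizers of integral functionals with highly discontinuous integrands}, J. Math. Anal. Appl. 142 (1989).

\bibitem{BG} A. Banerjee and N. Garofalo, \emph{Modica type gradient estimates for an inhomogeneous variant of the normalized $p$-Laplacian evolution}, Nonlinear Anal. 121 (2015).

\bibitem{BCN} H. Berestycki, L. A. Caffarelli and L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in: Analysis and Partial Differential Equations, Dekker, New York, 1990.

\bibitem{Ca} L. A. Caffarelli, \emph{Uniform Lipschitz regularity of a singular perturbation problem}, Differential Integral Equations 8 (1995).

\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Seg\`ala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994).

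\bibitem{CK} L. A. Caffarelli and C. E. Kenig, \emph{Gradient estimates for variable coefficient parabolic equations and singular perturbation problems}, Amer. J. Math. 120 (1998).

\bibitem{CLW} L. A. Caffarelli, C. Lederman and N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{CKS} M. Colombo, S. Kim and H. Shahgholian, \emph{A transmission problem with $(p,q)$-Laplacian}, Comm. Partial Differential Equations 48 (2023).

\bibitem{DPS} D. Danielli, A. Petrosyan and H. Shahgholian, \emph{A singular perturbation problem for the $p$-Laplace operator}, Indiana Univ. Math. J. 52 (2003).

\bibitem{DBD} E. De Giorgi, G. Buttazzo and G. Dal Maso, \emph{On the lower semicontinuity of certain integral functionals}, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur. 74 (1983).

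\bibitem{DS} D. De Silva and O. Savin, \emph{Lipschitz regularity of solutions to two-phase free boundary problems}, Int. Math. Res. Not. IMRN (2019).

\bibitem{DK} S. Dipierro and A. L. Karakhanyan, \emph{Stratification of free boundary points for a two-phase variational problem}, Adv. Math. 328 (2018).

\bibitem{GG} M. Giaquinta and E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982).

\bibitem{HHW} D. Han, J. He and Y. Wang, \emph{Gradient estimates for $\Delta_pu-|\nabla u|^q+b(x)|u|^{r-1}u=0$ on a complete Riemannian manifold and Liouville type theorems}, arXiv preprint, September 2023.

\bibitem{Ka} A. L. Karakhanyan, \emph{Regularity for the two-phase singular perturbation problems}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem{Li} G. M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations 16 (1991).

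\bibitem{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{PP} L. E. Payne and G. A. Philippin, \emph{Some maximum principles for nonlinear elliptic equations in divergence form with applications to capillary surfaces and to surfaces of constant mean curvature}, Nonlinear Anal. 3 (1979).

\bibitem{RR} A. Ratto and M. Rigoli, \emph{Gradient bounds and Liouville's type theorems for the Poisson equation on complete Riemannian manifolds}, Tohoku Math. J. 47 (1995).

\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

\bibitem{TZ} E. V. Teixeira and L. Zhang, \emph{Monotonicity theorems for Laplace Beltrami operator on Riemannian manifolds}, Adv. Math. 226 (2011).

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

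\bibitem{WZ} X. Wang and L. Zhang, \emph{Local gradient estimate for $p$-harmonic functions on Riemannian manifolds}, Comm. Anal. Geom. 19 (2011).

\end{thebibliography}

\end{document}
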